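\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Chaining, Rounding, and Convex Hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Talagrand's chaining functional of a set is, up to constants
and the diameter, the least error with which the set can be rounded at
random, without bias, while revealing a bounded amount of information. This
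holds for $\gamma_2$ in Hilbert space, and for $\gamma_{p/(p-1)}$ in
Schatten classes and noncommutative $L_p$-spaces with $1<p<2$. In the latter
spaces we deduce a majorizing measure theorem and a convex hull inequality.
In Hilbert space the argument makes no use of Gaussian processes, and so
solves Talagrand's problem of proving
$\gamma_2(\conv T)\lesssim\gamma_2(T)$ geometrically. The same argument
gives a generic chaining proof of the noncommutative Khintchine bound for
matrices of arbitrary rank.
\end{abstract}

\maketitle

\section{Introduction}

The size of a Gaussian process is decided by the metric structure of its
index set. The relevant invariants of a metric space $(T,d)$ are the
chaining functionals
$$
	\gamma_q(T) := \inf\sup_{x\in T}\sum_{n\ge 0}2^{n/q}d(x,T_n),
$$
where the infimum runs over all sequences of nets with $|T_n|<2^{2^n}$.
Their role is explained by Talagrand's majorizing measure theorem.

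\begin{thm}[\cite{Tal14}]
\label{thm:mm}
If $g$ is a standard Gaussian vector in $\mathbb{R}^d$, then
$$
	\E\bigg[\sup_{x\in T}\langle g,x\rangle\bigg] \asymp \gamma_2(T)
	\quad\mbox{for every }T\subseteq\mathbb{R}^d.
$$
\end{thm}

The left-hand side does not distinguish $T$ from its convex hull, and hence
\begin{equation}
\label{eq:hull}
	\gamma_2(\conv T)\lesssim\gamma_2(T).
\end{equation}
This is a statement about nets in Hilbert space, but its derivation gives no
hint as to which property of the norm is responsible for it. Talagrand has
asked for a proof that avoids Gaussian processes, and for versions of
\eqref{eq:hull} in other Banach spaces; see \cite[\S 2.4]{Tal14} and
\cite[\S 2.11]{Tal21}.

At a single scale there is no mystery. Maurey's method \cite{Pis81,CKP99}
approximates a point of $\conv T$ by an average of random points of $T$, and
gives good bounds on entropy numbers. The difficulty is to combine the
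scales without losing a factor that grows with their number. For convex
hulls of orthogonal vectors this was achieved by Talagrand
\cite[\S 8]{Tal96} using growth functionals, and much more simply by van
Handel \cite{vH18a} using real interpolation. The latter method was devised
with \eqref{eq:hull} in mind, but it is shown in \cite[\S 3.3]{vH18a} that a
small perturbation of the vectors can defeat it. That the problem is
delicate was confirmed by Zhang and Zhao \cite{ZZ26}, who disproved
\eqref{eq:hull} in $L_r$ for $2<r<\infty$, although Maurey's method works as
well there as it does in Hilbert space.

In this paper we identify a mechanism behind \eqref{eq:hull}. Let $Z$ be a
random vector with finitely many values in a normed space. A
\emph{rounding} of $Z$ is a random vector $X$ with finitely many values such
that $\E[X|Z]=Z$. Writing $I(X;Z)$ for mutual information, we define
$$
	R_p(T) := \diam(T)+\sup_Z\,\inf_X\,(\E\|X-Z\|^p)^{1/p},
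$$
where $Z$ ranges over the finitely valued random elements of $T$, and $X$
ranges over the roundings of $Z$ with $I(X;Z)\le 1$. The values of $X$ need
not lie in $T$.

Our main result is formulated in the space $L_p(\mathcal{M})$ of a von
Neumann algebra $\mathcal{M}$ with a normal semifinite faithful trace
$\tau$. The reader may think of matrices with the Schatten norm
$\|x\|=(\tr|x|^p)^{1/p}$; the case $p=2$ is that of Hilbert space.
Throughout the paper, $q:=p/(p-1)$.

\begin{thm}
\label{thm:main}
Let $1<p\le 2$. For every nonempty $T\subseteq L_p(\mathcal{M})$, we have
$$
	\gamma_q(T)\asymp R_p(T)\asymp\gamma_q(\conv T),
$$
with constants that depend only on $p$.
\end{thm}

When $p<2$, no canonical process is available to play the part of $g$ in
Theorem \ref{thm:mm}. We can however reverse the usual order of events, and
deduce a majorizing measure theorem from the geometry.

\begin{thm}
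\label{thm:linear}
Let $1<p\le 2$. For every nonempty $T\subseteq L_p(\mathcal{M})$, we have
$$
	\gamma_q(T)\asymp
	\sup_Y\,\E\bigg[\sup_{x\in T}\langle Y,x\rangle\bigg],
$$
with constants that depend only on $p$. Here $Y$ ranges over the symmetric,
finitely valued random elements of $L_p(\mathcal{M})^*$ such that
\begin{equation}
\label{eq:tail}
	\PP[\langle Y,x\rangle>t\|x\|]\le e^{1-t^q}
	\quad\mbox{for all }x\in L_p(\mathcal{M}),~t\ge 0.
\end{equation}
\end{thm}

Thus the generic chaining bound is attained by a \emph{linear} process on
every subset of a Schatten class with $1<p<2$. To our knowledge, neither
this fact nor the convex hull inequality was previously known in these
spaces. For $p=2$ both theorems could be derived from Theorem \ref{thm:mm};
the contribution in that case is the proof, which uses no random processes
and answers Talagrand's question.

A second question of the same kind concerns the noncommutative Khintchine
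inequality \cite{LP91}. By Theorem \ref{thm:mm}, its operator norm form
amounts to the following statement about nets. A density matrix is a
positive semidefinite matrix of trace one.

\begin{thm}
\label{thm:nck}
Let $A_1,\ldots,A_d$ be Hermitian $m\times m$ matrices, and let
$W\subset\mathbb{R}^d$ be the set of vectors $(\tr\rho A_k)_{k\le d}$, where
$\rho$ ranges over the density matrices. Then
$$
	\gamma_2(W)\lesssim\sqrt{\log(em)}\,
	\bigg\|\sum_{k=1}^dA_k^2\bigg\|_{\rm op}^{1/2}.
$$
\end{thm}

A chaining proof was asked for in \cite[\S 16.10]{Tal14}; see also
\cite[\S 3.1]{vH17}. Rudelson found such an argument for matrices of rank
one (cf.\ \cite[\S 16.7]{Tal14}), while the covering argument of
\cite{BGJLR24} allows any rank but loses a power of the dimension. We will
see that our proof of \eqref{eq:hull} applies almost unchanged, once
probability distributions are replaced by density matrices.

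Let us describe the idea in Hilbert space. Roundings are well suited to
convex hulls: to round a convex combination, we pick one of its terms at
random and round that. The issue is to bound $\gamma_2$ by $R_2$. To this
end, consider
$$
	\inf_X\big\{rI(X;Z)+r^{-1}\E\|X-Z\|^2\big\},
$$
where the infimum is over all roundings of $Z$. Averaging two independent
roundings at most doubles the information and exactly halves the variance.
This quantity therefore does not increase when $r$ is halved, so that
nothing is lost in passing from one scale to the next. Now suppose that $Z$
is spread over $N$ clusters at mutual distance much larger than
$r\sqrt{\log N}$. An optimal $X$ must reveal the cluster. For if it did not,
the error of the nearest cluster rule would be correlated with the noise
$X-Z$, and could be used to cancel part of that noise at a cost of only
$\log N$ in information. Conditioning on the cluster thus releases an amount
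of information of order $\log N$. This is a growth condition in the sense of
Talagrand.

Several ingredients are borrowed. Averaging independent samples is Maurey's
idea, and the cancellation of noise is a form of the classical method of
control variates. We pass from the growth condition to nets by adapting van
Handel's interpolation proof of Theorem \ref{thm:mm} in \cite{vH18b}.
Information theory has been applied to Theorem \ref{thm:mm} itself by Liu
\cite{Liu25} and Zadik \cite{Zad26}, and unbiased rounding to the vertices
of a polytope is familiar in distributed optimization \cite{GKMM21}.

Section \ref{sec:round} contains the general principles and the proof of
Theorem \ref{thm:main} in Hilbert space. Theorem \ref{thm:nck} is proved in
section \ref{sec:matrix}. In section \ref{sec:est} we relate chaining to
statistical estimation in any metric space, and use this to treat the case
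$p<2$ and to prove Theorem \ref{thm:linear}.

\section{Chaining, Rounding, and Convex Hulls}
\label{sec:round}

We first fix notation and recall the known results that will be used. We
then formulate a growth condition for functionals of random variables,
construct roundings of convex hulls, and verify the growth condition in
Hilbert space.

\subsection{Preliminaries}

Normed spaces are regarded as real, logarithms are natural, and balls
$B(x,s)$ are closed. The constants implicit in $\lesssim$ and $\asymp$ may
depend on $p$, but on nothing else. The entropy numbers of a set $A$ are
$$
	e_n(A):=\inf_{|S|<2^{2^n}}\sup_{x\in A}d(x,S).
$$
Up to constants, it is immaterial whether the nets that define $\gamma_q(T)$
lie in $T$ or in an ambient space, or whether they are replaced by
increasing partitions \cite[\S 2.3]{Tal14}. By Tychonoff's theorem, the
version with partitions is the supremum of its values on finite subsets.
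Upper bounds on $\gamma_q$ therefore need only be proved for finite sets. We
use van Handel's contraction principle in the following form; its proof is
an elementary partitioning argument.

\begin{lem}[{\cite[Theorem 3.1]{vH18b}}]
\label{lem:contr}
There is $a_0>0$, depending only on $q$, with the following property. If $T$
is a finite metric space and $u_n:T\to\mathbb{R}_+$ satisfy
$$
	e_n(A)\le a_0\diam(A)+\max_{x\in A}u_n(x)
$$
for all $n\ge 0$ and nonempty $A\subseteq T$, then
$\gamma_q(T)\lesssim\max_{x\in T}\sum_{n\ge 0}2^{n/q}u_n(x)$.
\end{lem}

For finitely valued random variables, $H$ denotes Shannon entropy and
$I(X;Z)=H(X)-H(X|Z)$. We need the following standard facts
\cite[Chapter 2]{CT06}. First, $I(f(X);Z)\le I(X;Z)\le H(X)$ for any
function $f$. Second,
\begin{equation}
\label{eq:subadd}
	I(X,X';Z)\le I(X;Z)+I(X';Z)
\end{equation}
when $X,X'$ are conditionally independent given $Z$. Third,
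\begin{equation}
\label{eq:chain}
	I(X;Z)=I(X;M)+I(X;Z|M)
\end{equation}
when $M$ is a function of $Z$. Finally, if $M$ is uniform on
$\{1,\ldots,N\}$ with $N\ge 2$, and $\hat M$ takes values in the same set,
then
\begin{equation}
\label{eq:fano}
	\PP[\hat M\ne M]\le\tfrac{1}{16}\quad\mbox{implies}\quad
	I(\hat M;M)\ge\tfrac12\log N.
\end{equation}
Indeed, Fano's inequality gives
$I(\hat M;M)\ge\frac{15}{16}\log N-h(\frac1{16})$, where $h$ is the binary
entropy function, and $h(\frac1{16})<\frac{7}{16}\log 2$.

\subsection{A growth condition}

In this subsection, $T$ is any finite metric space.

\begin{defn}
\label{defn:sep}
Let $l\ge 0$ be an integer. A random element $Z$ of $T$ is called
\emph{$l$-separated} if we are given $N\ge 2$, a number
$$
	b\ge 32\cdot 2^{-l}(\log N)^{1/p},
$$
points $x_1,\ldots,x_N\in T$ at mutual distance at least $b$, and a uniform
random element $M$ of $\{1,\ldots,N\}$, such that $d(Z,x_M)\le b/16$.
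\end{defn}

In this situation $M$ is a function of $Z$. We always denote by $Z_i$ a
random variable whose law is that of $Z$ given $M=i$.

\begin{prop}
\label{prop:growth}
Suppose that $\diam(T)\le 1$. To the law of each random element $Z$ of $T$,
let there be associated numbers $2\ge F_0(Z)\ge F_1(Z)\ge\cdots\ge 0$. If
\begin{equation}
\label{eq:growth}
	F_l(Z)\ge 2^{-l-1}\log N+\min_{i\le N}F_{l+1}(Z_i)
\end{equation}
whenever $Z$ is $l$-separated, then $\gamma_q(T)\lesssim 1$.
\end{prop}

\begin{proof}
For $A\subseteq T$, let $F_l(A)$ be the supremum of $F_l(Z)$ over all $Z$
with values in $A$. For $s>0$, let $l_n(s)$ be the least integer $l\ge 0$
with $32\cdot 2^{n/p-l}\le s$, and put
$$
	G_n(x,s):=F_{l_n(s)}(B(x,s)).
$$
This quantity is nondecreasing in $s$ and nonincreasing in $n$. Fix
$a:=\min(a_0,1)/400$, and consider the interpolation functional
$$
	K_n(x):=\inf_{s>0}\{a2^{n/q}s+2-G_n(x,s)\}\in[0,2].
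$$
Choose $s_n(x)>0$ that attains the infimum to within $a2^{-n}$. Then
$as_0(x)\le 2+a$. For $n\ge 1$, testing $K_{n-1}(x)$ with $s=s_n(x)$ gives
$$
	a(1-2^{-1/q})2^{n/q}s_n(x)\le K_n(x)-K_{n-1}(x)+a2^{-n}.
$$
Summing over $n$, we find that
\begin{equation}
\label{eq:sums}
	\sum_{n\ge 0}2^{n/q}s_n(x)\lesssim 1\quad\mbox{for every }x\in T.
\end{equation}

Now fix $n\ge 0$ and a nonempty $A\subseteq T$, and set
$$
	\sigma:=\max_{x\in A}s_n(x),\qquad
	b:=\tfrac12e_n(A),\qquad
	\varrho:=\diam(A)+\sigma.
$$
Suppose that $b>16\sigma$. As $b<e_n(A)$, there are $N=2^{2^n}$ points
$x_i\in A$ at mutual distance at least $b$. Let $l=l_n(b)$. Since $b\le 1$
we have $l\ge 1$, so the minimality of $l$ gives
$32\cdot 2^{n/p-l}>b/2>\sigma$. Consequently
$$
	l_n(\sigma)\ge l+1,\qquad l_n(\varrho)\le l,\qquad
	2^{-l-1}\log N\ge\tfrac{1}{200}2^{n/q}b.
$$
The uniform mixture of any laws on the balls $B(x_i,\sigma)$ is
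$l$-separated, and is supported in $B(x_k,\varrho)$ for every $k$. If $k$
minimizes $F_{l+1}(B(x_k,\sigma))$, then \eqref{eq:growth} yields
$$
	G_n(x_k,\varrho)\ge G_n(x_k,\sigma)+\tfrac{1}{200}2^{n/q}b.
$$
On the other hand, as $s_n(x_k)\le\sigma$ is a near-minimizer,
$$
	G_n(x_k,\varrho)-G_n(x_k,\sigma)\le
	G_n(x_k,\varrho)-G_n(x_k,s_n(x_k))\le a2^{n/q}\varrho+a2^{-n}.
$$
Thus $e_n(A)\le 400a(\varrho+2^{-n-n/q})$. If instead $b\le 16\sigma$, then
$e_n(A)\le 32\sigma$. In both cases
$$
	e_n(A)\le a_0\diam(A)+\max_{x\in A}\{32s_n(x)+2^{-n-n/q}\},
$$
and we conclude by Lemma \ref{lem:contr} and \eqref{eq:sums}.
\end{proof}

\subsection{Rounding a convex hull}

The easy half of Theorem \ref{thm:main} holds for any norm: we round a point
by selecting at random a single link of its chain.

\begin{lem}
\label{lem:easy}
In every normed space, $R_p(\conv T)\lesssim\gamma_q(T)$.
\end{lem}

\begin{proof}
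Clearly $\diam(\conv T)=\diam(T)\le 2\gamma_q(T)$. A finitely valued
$Z\in\conv T$ lies in the convex hull of finitely many points, so we may
assume that $T$ is finite. By homogeneity, it suffices to show that
$R_p(\conv T)\lesssim 1$ when $\gamma_q(T)<1/24$.

Choose nets $T_n$ that witness this inequality, with $T_n=T$ for large $n$.
After a translation, $T_0=\{0\}$. Let $\pi_n(x)$ be a point of $T_n$ nearest
to $x\in T$, and define
$$
	v_n(x):=\pi_n(x)-\pi_{n-1}(x),\qquad w_n(x):=2^{-n/p}\|v_n(x)\|
$$
for $n\ge 1$. Then $x=\sum_nv_n(x)$ is a finite sum, and
$$
	\sum_{n\ge 1}2^nw_n(x)=\sum_{n\ge 1}2^{n/q}\|v_n(x)\|\le\frac18.
$$
Given $Z$, draw a point $x\in T$ from a distribution with mean $Z$. Then set
$L=n$ and $X=v_n(x)/w_n(x)$ with probability $w_n(x)$ for each $n\ge 1$, and
set $L=0$ and $X=0$ with the remaining probability. We have $\E[X|Z]=Z$ and
$$
	\E\|X\|^p=\E[2^L\one_{L\ge 1}]\le\tfrac18.
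$$
Given $L=n\ge 1$, the vector $X$ has at most $2^{2^{n+1}}$ possible values.
Comparing the law of $L$ with the distribution $(2^{-n-1})_{n\ge 0}$ gives
$H(L)\le(1+\E L)\log 2$. Therefore
$$
	I(X;Z)\le H(L)+H(X|L)\le
	\big(1+\tfrac18+\tfrac14\big)\log 2<1.
$$
Finally, $\E\|X-Z\|^p\le 2^p\,\E\|X\|^p$ by Jensen's inequality.
\end{proof}

As $R_p$ is monotone, Theorem \ref{thm:main} will follow once we show that
\begin{equation}
\label{eq:hard}
	\gamma_q(T)\lesssim R_p(T)\quad\mbox{for every finite }T.
\end{equation}
Indeed, \eqref{eq:hard} then holds for all sets, so that
$$
	\gamma_q(T)\lesssim\gamma_q(\conv T)\lesssim R_p(\conv T)
	\lesssim\gamma_q(T)\lesssim R_p(T)\le R_p(\conv T).
$$

\subsection{Hilbert space}
\label{sec:hilbert}

We now take $p=2$. For a finitely valued random vector $Z$ in a Hilbert
space, define
\begin{equation}
\label{eq:F}
	F_l(Z):=\inf_X\big\{2^{-l}I(X;Z)+2^l\,\E\|X-Z\|^2\big\},
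\end{equation}
where the infimum is over all roundings of $Z$. The next result contains all
the geometry that is needed for \eqref{eq:hull}.

\begin{prop}
\label{prop:hilbert}
The functionals \eqref{eq:F} are nonincreasing in $l$, and satisfy
\eqref{eq:growth} whenever $Z$ is $l$-separated.
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $X$ be a rounding of $Z$, and let $X'$ be a
conditionally independent copy of $X$ given $Z$. Then $\bar X=(X+X')/2$ is a
rounding with
$$
	I(\bar X;Z)\le 2I(X;Z),\qquad
	\E\|\bar X-Z\|^2=\tfrac12\E\|X-Z\|^2.
$$
This shows that $F_{l+1}(Z)\le F_l(Z)$.

\textbf{Step 2.} Let $Z$ be $l$-separated and write $r=2^{-l}$. Let $X$
attain $F_l(Z)$ to within $\varepsilon$, where $0<\varepsilon\le r\log N$.
Let $\hat M$ be the least index for which $x_{\hat M}$ is nearest to $X$,
and put
$$
	U:=x_{\hat M}-x_M,\qquad \delta^2:=\E\|U\|^2.
$$
Either $U=0$ or $\|U\|\ge b$. Expanding the squares in
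$\|X-x_{\hat M}\|^2\le\|X-x_M\|^2$ therefore gives
$$
	\|U\|^2\le 2\langle X-Z,U\rangle+2\langle Z-x_M,U\rangle
	\le 2\langle X-Z,U\rangle+\tfrac18\|U\|^2.
$$
In particular, $\E\langle X-Z,U\rangle\ge\delta^2/4$.

Define $\hat M'$ and $U'$ in the same way from the copy $X'$, and let
$$
	\tilde X:=X-\tfrac18(U-U')=X-\tfrac18(x_{\hat M}-x_{\hat M'}).
$$
This is again a rounding of $Z$. It is a function of $(X,\hat M')$, so
\eqref{eq:subadd} yields
$$
	I(\tilde X;Z)\le I(X;Z)+\log N.
$$
By conditional independence, $\E\langle X-Z,U'\rangle=0$ and
$\E\|U-U'\|^2\le 2\delta^2$. Hence
$$
	\E\|\tilde X-Z\|^2\le
	\E\|X-Z\|^2-\frac{\delta^2}{16}+\frac{\delta^2}{32}
	=\E\|X-Z\|^2-\frac{\delta^2}{32}.
$$

\textbf{Step 3.} As $\tilde X$ cannot improve on $X$ by more than
$\varepsilon$, we must have
$$
	\frac{\delta^2}{32r}\le r\log N+\varepsilon\le 2r\log N.
$$
Thus $\PP[\hat M\ne M]\le\delta^2/b^2\le 64r^2\log N/b^2\le 1/16$, and
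\eqref{eq:fano} gives $I(X;M)\ge\frac12\log N$. Conditionally on $M=i$, the
vector $X$ is a rounding of $Z_i$. By \eqref{eq:chain},
\begin{align*}
	F_l(Z)+\varepsilon&\ge rI(X;M)+rI(X;Z|M)+r^{-1}\E\|X-Z\|^2\\
	&\ge\frac r2\log N+\frac1N\sum_{i=1}^NF_l(Z_i).
\end{align*}
Letting $\varepsilon\downarrow 0$ and using Step 1, we obtain
\eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $p=2$]
If $T$ is finite and $R_2(T)\le 1$, then $\diam(T)\le 1$ and $F_0(Z)\le 2$
for every random element $Z$ of $T$. Propositions \ref{prop:growth} and
\ref{prop:hilbert} give $\gamma_2(T)\lesssim 1$, and \eqref{eq:hard} follows
by homogeneity.
\end{proof}

\begin{rem}
The norm entered only through the expansion of a square, which was used in
two opposite ways. Step 1 is a smoothness property, and it must hold with
constant exactly one because it is iterated. Step 2 is a convexity property:
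removing a component of size $\delta$ from the noise lowers the squared norm
by a multiple of $\delta^2$, however large the noise may be. Smoothness up to
a constant, which is all that Maurey's method requires, is not enough by
\cite{ZZ26}.
\end{rem}

\section{Matrix Roundings}
\label{sec:matrix}

A point of the set $W$ in Theorem \ref{thm:nck} is not given as the mean of
a random vector, since the matrices $A_k$ need not commute. In this section
we enlarge the notion of rounding to allow for this.

\subsection{Variance and information}

A \emph{matrix rounding} of a finitely valued random vector
$Z\in\mathbb{R}^d$ consists of density matrices $\rho_z$, one for each value
$z$ of $Z$, and Hermitian matrices $X=(X_1,\ldots,X_d)$ of the same size,
such that $\tr\rho_zX_k=z^k$. (Superscripts on vectors denote coordinates in
this section.) Its variance and information are
$$
	v:=\E\sum_{k=1}^d\tr\rho_Z(X_k-Z^k)^2,\qquad
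	\chi:=S(\E\rho_Z)-\E S(\rho_Z),
$$
where $S(\rho)=-\tr\rho\log\rho$. For $m\times m$ matrices we have
$0\le\chi\le\log m$.

We use two standard facts \cite[\S 11.3 and Theorem 12.1]{NC00}. First, by
subadditivity of $S$, the information of a family $\rho_z\otimes\rho_z'$ is
at most the sum of the informations of its factors. The second is Holevo's
bound: if $E_j\ge 0$ are matrices with $\sum_jE_j=1$, if $\sigma_i$ are
density matrices, and if $\PP[\hat M=j|M=i]=\tr\sigma_iE_j$, then
\begin{equation}
\label{eq:holevo}
	I(\hat M;M)\le S(\E\sigma_M)-\E S(\sigma_M).
\end{equation}

\subsection{The noncommutative Khintchine bound}

The only part of section \ref{sec:hilbert} that has no meaning for matrices
is the choice of a nearest point. We replace it by an analogue of sampling
from the posterior distribution, which is defined through the Lyapunov
equation of Personick's theory of quantum estimation \cite{Per71}.

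\begin{prop}
\label{prop:matrix}
Let $F_l(Z):=\inf\{2^{-l}\chi+2^lv\}$, where the infimum is over all matrix
roundings of $Z$. These functionals are nonincreasing in $l$, and satisfy
\eqref{eq:growth} whenever $Z$ is $l$-separated (with $p=2$).
\end{prop}

\begin{proof}
\textbf{Step 1.} The matrices $\rho_z\otimes\rho_z$ and
$\frac12(X\otimes 1+1\otimes X)$ form a matrix rounding with information at
most $2\chi$ and variance $v/2$. Thus $F_{l+1}\le F_l$.

\textbf{Step 2.} Let $Z$ be $l$-separated, let $r=2^{-l}$, and take a matrix
rounding that attains $F_l(Z)$ to within $\varepsilon\le r\log N$. Write
$\sigma=\E\rho_Z$ and $\sigma_i=\E[\rho_Z|M=i]$. Compressing all matrices to
the range of $\sigma$ preserves the means and $\chi$ and does not increase
$v$, so we may assume that $\sigma$ is invertible. The matrices
$$
	E_i:=\frac2N\int_0^\infty e^{-t\sigma}\sigma_ie^{-t\sigma}\,dt
$$
are positive semidefinite, sum to the identity, and satisfy
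\begin{equation}
\label{eq:lyap}
	\tfrac12(\sigma E_i+E_i\sigma)=\tfrac1N\sigma_i.
\end{equation}
Let $\hat M$ have the conditional law $\PP[\hat M=j|Z]=\tr\rho_ZE_j$, and
put $\delta^2:=\E\|x_{\hat M}-x_M\|^2$. By \eqref{eq:lyap},
$$
	\PP[M=i,\hat M=j]=\tfrac12\tr\sigma(E_iE_j+E_jE_i)
$$
is symmetric in $i,j$, so that
$\E\langle x_M,x_M-x_{\hat M}\rangle=\delta^2/2$.

Define $C_k:=\sum_jx_j^kE_j$. Using \eqref{eq:lyap} once more, we have
$\mathrm{Re}\tr\sigma X_kE_j=\E[Z^k\one_{M=j}]$. The covariance of $X$ and
$C$ is therefore
$$
	\E\sum_{k}\mathrm{Re}\tr\rho_Z(X_k-Z^k)C_k
	=\E\langle Z,x_M-x_{\hat M}\rangle
	\ge\frac{\delta^2}{2}-\frac{\delta^2}{16}\ge\frac{\delta^2}{4},
$$
where we used that $\|Z-x_M\|\le\|x_M-x_{\hat M}\|/16$ when $\hat M\ne M$.

Next, let $\rho_z':=\diag(\tr\rho_zE_j)_{j\le N}$ and
$C_k':=\diag(x_j^k)_{j\le N}$. As $\tr\rho_z'C_k'=\tr\rho_zC_k$, we obtain a
new matrix rounding of $Z$ by setting
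$$
	\tilde\rho_z:=\rho_z\otimes\rho_z',\qquad
	\tilde X:=\big(X-\tfrac18C\big)\otimes 1+\tfrac18(1\otimes C').
$$
Its information is at most $\chi+\log N$. To bound its variance, note that
for real $a_j$ and $D=\sum_ja_jE_j$ we have
$\sum_ja_j^2E_j-D^2=\sum_j(a_j-D)E_j(a_j-D)\ge 0$. Hence
$$
	\E\sum_k\tr\rho_Z(C_k-x_M^k)^2\le
	\E\sum_k\tr\rho'_Z(C'_k-x_M^k)^2=\delta^2,
$$
and so the variances of $C$ and $C'$ about their conditional means are at
most $\delta^2$. Variances add over tensor factors. The new rounding thus
has variance at most
$$
	v-\frac14\cdot\frac{\delta^2}{4}+\frac{2\delta^2}{64}
	=v-\frac{\delta^2}{32}.
$$

\textbf{Step 3.} Exactly as in Proposition \ref{prop:hilbert},
near-optimality forces $\PP[\hat M\ne M]\le 1/16$. Let $\chi_i$ be the
information of our original matrices viewed as a rounding of $Z_i$. Then
\eqref{eq:holevo} and \eqref{eq:fano} give
$$
	\chi-\frac1N\sum_{i=1}^N\chi_i=S(\sigma)-\E S(\sigma_M)
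	\ge I(\hat M;M)\ge\frac12\log N.
$$
It follows that $F_l(Z)+\varepsilon\ge\frac r2\log N+\frac1N\sum_iF_l(Z_i)$,
which implies \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nck}]
Let $L=\log(em)$, and normalize so that $\|\sum_kA_k^2\|_{\rm op}\le 1/(4L)$.
Then $\diam(W)\le 1$, since $(\tr\rho A_k)^2\le\tr\rho A_k^2$. For each
$z\in W$, choose a density matrix $\omega_z$ with $\tr\omega_zA_k=z^k$, and
define the $(m+1)\times(m+1)$ matrices
$$
	\rho_z:=L^{-1}\omega_z\oplus(1-L^{-1}),\qquad X_k:=LA_k\oplus 0.
$$
These form a matrix rounding of any finitely valued $Z\in W$, with
$v\le L\|\sum_kA_k^2\|_{\rm op}\le 1$ and $\chi\le L^{-1}\log m\le 1$. Thus
$F_0(Z)\le 2$, and it remains to apply Propositions \ref{prop:growth} and
\ref{prop:matrix} to the finite subsets of $W$.
\end{proof}

\begin{rem}
Applying Theorem \ref{thm:nck} to $A_k\oplus(-A_k)$, and using only the
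elementary upper bound of Theorem \ref{thm:mm}, we recover
$$
	\E\bigg\|\sum_kg_kA_k\bigg\|_{\rm op}\lesssim
	\sqrt{\log(em)}\,\bigg\|\sum_kA_k^2\bigg\|_{\rm op}^{1/2}.
$$
No moment or Laplace transform of the random matrix has been computed. The
proof does use operator theory, through the two facts about $S$ quoted
above.
\end{rem}

\section{Estimation and Noncommutative
\texorpdfstring{$L_p$}{Lp}-Spaces}
\label{sec:est}

For $p<2$ we cannot expand squares, and the growth condition has a different
source. We will not improve the rounding, but rather the way in which its
independent copies are combined: the sample mean will be replaced by an
estimator whose normalized errors can be summed over all scales.

\subsection{Chaining and estimation}

The link between estimation and chaining holds in any metric space. Its
proof keeps track of the information per sample, much as in the theory of
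multilevel diversity coding \cite{RYH97}.

\begin{prop}
\label{prop:est}
Let $T$ be a finite metric space with $\diam(T)\le 1$. Suppose that for every
random element $Z$ of $T$, there are a finitely valued random variable $X$
with $I(X;Z)\le 1$ and $T$-valued estimators
$\hat Z_m=\hat Z_m(X_1,\ldots,X_{2^m})$ such that
$$
	\sum_{m\ge 0}2^{m(p-1)}\,\E[d(\hat Z_m,Z)^p]\le 1,
$$
where $X_1,X_2,\ldots$ are conditionally independent copies of $X$ given
$Z$. Then $\gamma_q(T)\lesssim 1$.
\end{prop}

\begin{proof}
Write $X^{(l)}=(X_1,\ldots,X_{2^l})$, and let $F_l(Z)$ be the infimum of
\begin{equation}
\label{eq:obj}
	2^{-l}I(X^{(l)};Z)+\sum_{m\ge l}2^{m(p-1)}\,\E[d(\hat Z_m,Z)^p]
\end{equation}
over all finitely valued $X$ and all estimators. By assumption $F_0\le 2$.
The first term is nonincreasing in $l$ by \eqref{eq:subadd}, and so
$F_{l+1}\le F_l$.

Let $Z$ be $l$-separated, and fix any $X$ and any estimators. By
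\eqref{eq:chain} and \eqref{eq:subadd}, the quantity \eqref{eq:obj} is at
least
$$
	2^{-l}I(X^{(l)};M)+2^{l(p-1)}\,\E[d(\hat Z_l,Z)^p]
	+\frac1N\sum_{i=1}^NF_{l+1}(Z_i).
$$
Let $\hat M$ be the least index for which $x_{\hat M}$ is nearest to
$\hat Z_l$. If $\PP[\hat M\ne M]\le 1/16$, the first term is at least
$2^{-l-1}\log N$ by \eqref{eq:fano}. Otherwise, as $d(\hat Z_l,Z)\ge b/4$
whenever $\hat M\ne M$, the second term is at least
$$
	\tfrac1{16}2^{l(p-1)}(b/4)^p\ge\tfrac1{16}8^p\,2^{-l}\log N
	\ge 2^{-l-1}\log N.
$$
This proves \eqref{eq:growth}, and Proposition \ref{prop:growth} applies.
\end{proof}

\subsection{Estimating a mean}

For a $\tau$-measurable operator $x$ and $t\ge 0$, let
$$
	\nu(x,t):=\tau(\one_{(t,\infty)}(|x|)).
$$
For matrices, this counts the singular values that exceed $t$. We recall the
following facts from \cite{FK86}. We have
\begin{equation}
\label{eq:weyl}
	\nu(x+y,s+t)\le\nu(x,s)+\nu(y,t),\qquad
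	\tau(|x|^r)=r\int_0^\infty t^{r-1}\nu(x,t)\,dt
\end{equation}
for $r>0$, and $\nu(xx^*,t)=\nu(x^*x,t)$. If $P$ is a projection, then
$\nu(Px,0)$ and $\nu(xP,0)$ are at most $\tau(P)$. If $0\le x\le y$, then
$\nu(x,t)\le\nu(y,t)$, and hence $\tau(f(x))\le\tau(f(y))$ for every
continuous nondecreasing $f$ with $f(0)=0$.

The square in the following lemma is what will allow us to sum over scales.
It reflects the fact that a large singular value requires the cooperation of
two summands.

\begin{lem}
\label{lem:count}
Let $Y_1,\ldots,Y_j$ be independent, centered, finitely valued self-adjoint
random elements of $L_2(\mathcal{M})$ with $\|Y_i\|_{\rm op}\le 2$, and let
$B=\sum_i\E Y_i^2$. Then
$$
	\E\,\nu(Y_1+\cdots+Y_j,3)\le 3\,\tau(\min(B,1)^2).
$$
\end{lem}

\begin{proof}
Let $\Sigma=\sum_iY_i$, $P=\one_{(1,\infty)}(B)$, $Q=1-P$, and $V_i=QY_iQ$.
As $\Sigma=Q\Sigma Q+P\Sigma+Q\Sigma P$, we have
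$\nu(\Sigma,3)\le 2\tau(P)+\nu(Q\Sigma Q,3)$. Write
$$
	(Q\Sigma Q)^2=D+J,\qquad
	D:=\sum_iV_i^2,\qquad J:=\sum_{i\ne k}V_iV_k,
$$
so that $\nu(Q\Sigma Q,3)=\nu(D+J,9)\le\nu(D,5)+\nu(J,1)$. We bound both
terms by means of
$$
	w:=\sum_{i\ne k}\tau(|V_iV_k|^2)=\sum_{i\ne k}\tau(V_i^2V_k^2).
$$

Let $\mathbf{V}$ be the $j\times j$ block matrix with first row
$(V_1,\ldots,V_j)$ and zeros elsewhere. Then
$\nu(D,5)=\nu(\mathbf{V}\mathbf{V}^*,5)=\nu(\mathbf{V}^*\mathbf{V},5)$. The
diagonal part of $\mathbf{V}^*\mathbf{V}=(V_iV_k)_{i,k}$ has operator norm at
most $4$, and the remainder has squared $L_2$-norm $w$. Therefore
$\nu(D,5)\le w$. Next, as the $V_i$ are independent and centered,
$$
	\E\,\nu(J,1)\le\E\,\tau(J^2)=
	\sum_{i\ne k}\E\big[\tau(V_iV_k^2V_i)+\tau((V_iV_k)^2)\big]\le 2\,\E w,
$$
where we used Cauchy--Schwarz in the last step. Finally,
$\sum_i\E V_i^2\le QBQ$ gives
$$
	\E w=\sum_{i\ne k}\tau(\E V_i^2\,\E V_k^2)\le\tau((QBQ)^2).
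$$
Since $\tau(P)+\tau((QBQ)^2)=\tau(\min(B,1)^2)$, the lemma follows.
\end{proof}

Our estimator is the point that agrees best with the truncated sample means
at all truncation levels simultaneously. Spectral truncation is a standard
device in the estimation of matrix means \cite{Min18}. For real random
variables, the following bound is close in spirit to the Baum--Katz theorem
\cite{BK65}.

\begin{prop}
\label{prop:mean}
Let $1<p<2$, and let $T$ be a finite set of self-adjoint elements of
$L_p(\mathcal{M})$. There are $T$-valued functions $\hat z_j$ such that
$$
	\sum_{j\in\{1,2,4,8,\ldots\}}j^{p-1}\,
	\E\|\hat z_j(X_1,\ldots,X_j)-z\|^p\lesssim\E\|X\|^p
$$
whenever $X_1,X_2,\ldots$ are independent copies of a finitely valued
self-adjoint random element $X$ of $L_p(\mathcal{M})$ with mean $z\in T$.
\end{prop}

\begin{proof}
For $u>0$ and $y\in T$, define
$$
	\Sigma_j(u):=\sum_{i=1}^jX_i\one_{[-u,u]}(X_i),\qquad
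	\Delta_j(y):=\int_0^\infty u^{p-1}\nu(\Sigma_j(u)-jy,4u)\,du,
$$
and let $\hat z_j$ minimize $\Delta_j$ over $T$. By \eqref{eq:weyl},
\begin{equation}
\label{eq:mindist}
	\frac{j^p\|\hat z_j-z\|^p}{p\,8^p}
	=\int_0^\infty u^{p-1}\nu(j\hat z_j-jz,8u)\,du
	\le\Delta_j(\hat z_j)+\Delta_j(z)\le 2\Delta_j(z).
\end{equation}
To estimate $\Delta_j(z)$, let $\varphi(t):=\min(t^2,|t|)$ and
$A_u:=\E\,\varphi(X/u)$. We can write
$$
	u^{-1}(\Sigma_j(u)-jz)=\sum_{i=1}^jY_i-B_++B_-,
$$
where $Y_i$ is obtained by centering $u^{-1}X_i\one_{[-u,u]}(X_i)$, and
$$
	B_\pm:=ju^{-1}\,\E[|X|\one_{(u,\infty)}(\pm X)].
$$
Note that $\|Y_i\|_{\rm op}\le 2$, $\sum_i\E Y_i^2\le jA_u$, and
$0\le B_\pm\le jA_u$. Lemma \ref{lem:count} and \eqref{eq:weyl} therefore
give
\begin{align*}
	\E\,\nu(\Sigma_j(u)-jz,4u)
	&\le 3\,\tau(\min(jA_u,1)^2)+2\,\nu(jA_u,\tfrac12)\\
	&\le 11\,\tau(\min(jA_u,1)^2).
\end{align*}
For every $a\ge 0$ we have $\sum_{m\ge 0}2^{-m}\min(2^ma,1)^2\le 4a$, as is
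seen by splitting the sum where $2^ma$ crosses $1$. Combining this with
\eqref{eq:mindist}, we obtain
\begin{align*}
	\sum_{j\in\{1,2,4,\ldots\}}j^{p-1}\,\E\|\hat z_j-z\|^p
	&\lesssim\int_0^\infty u^{p-1}\tau(A_u)\,du\\
	&=\bigg(\frac1{p-1}+\frac1{2-p}\bigg)\E\|X\|^p.
	\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $1<p<2$]
We verify \eqref{eq:hard}. The real-linear map
$x\mapsto\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$
multiplies norms by $2^{1/p}$, so we may assume that $T$ and all roundings
are self-adjoint. We may also assume that $0\in T$. Suppose that $R_p(T)<c$,
where $c\le 1$ is to be chosen. Then $\diam(T)\le 1$, and each random element
$Z$ of $T$ has a rounding $X$ with $I(X;Z)\le 1$ and $\E\|X\|^p\le c^p$.
Apply Proposition \ref{prop:mean} conditionally on $Z$. If $c$ is small
enough in terms of $p$, the assumption of Proposition \ref{prop:est} holds,
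and so $\gamma_q(T)\lesssim 1$. Homogeneity completes the proof.
\end{proof}

\begin{rem}
The constant in Proposition \ref{prop:mean} diverges as $p\uparrow 2$. This
is unavoidable, as the mean of a Bernoulli variable cannot in general be
estimated with squared error $o(1/j)$. It is for this reason that in Hilbert
space the rounding had to be optimized afresh at every scale.
\end{rem}

\subsection{Linear processes}

It remains to prove Theorem \ref{thm:linear}. We show by duality that if all
linear processes are small on $T$, then $T$ admits good roundings.

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Denote the supremum over $Y$ by $\Lambda(T)$. The inequality
$\Lambda(T)\lesssim\gamma_q(T)$ is the generic chaining bound for processes
whose increments satisfy \eqref{eq:tail}; see \cite[Theorem 3.2]{Dir15}. For
the converse it suffices, by Theorem \ref{thm:main}, to show that
$R_p(T)\lesssim 1$ when $\Lambda(T)\le 1/2$. Both quantities are translation
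invariant, so we assume that $0\in T$. Taking for $Y$ a unit functional with
a random sign shows that $\diam(T)\le 1$.

Fix a finitely valued $Z\in T$. For each event $A\in\sigma(Z)$ of positive
probability, put $L(A):=\log(e/\PP[A])$. Let $\mathcal{K}$ be the convex hull
of the random vectors
$$
	\frac{x\one_A}{\PP[A]\,L(A)^{1/q}},\qquad\|x\|\le 1.
$$
There are finitely many such events and $L_p(\mathcal{M})$ is reflexive, so
the symmetric convex set $\mathcal{K}$ is weakly compact. We claim that
$Z\in\mathcal{K}$. Otherwise, the Hahn--Banach theorem gives a
$\sigma(Z)$-measurable $Y$ with $\E\langle Y,Z\rangle>1$ and
$$
	\E[\langle Y,x\rangle|A]\le L(A)^{1/q}\|x\|\quad
	\mbox{for all }A\mbox{ and }x.
$$
The choice $A=\{\langle Y,x\rangle>t\|x\|\}$ shows that $Y$ satisfies
\eqref{eq:tail}, and hence so does $\epsilon Y$ for an independent random
sign $\epsilon$. As $0\in T$, we would have
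$\Lambda(T)\ge\frac12\E\langle Y,Z\rangle>\frac12$, which is a contradiction.

We can therefore write $Z$ as a finite convex combination
$$
	Z=\sum_i\lambda_i\frac{x_i\one_{A_i}}{a_iL_i^{1/q}},\qquad
	\|x_i\|\le 1,\quad a_i:=\PP[A_i],\quad L_i:=L(A_i).
$$
By repeating terms, we may assume that $\theta_i:=\lambda_i/(a_iL_i)\le 1$.
Given $Z$, let $\delta_i$ be independent Bernoulli variables with means
$\theta_i\one_{A_i}$. Then $X:=\sum_i\delta_iL_i^{1/p}x_i$ is a rounding of
$Z$. Using \eqref{eq:subadd} and $t\log(1/t)\le h(t)\le t\log(e/t)$, we find
$$
	I(X;Z)\le\sum_i\big(h(a_i\theta_i)-a_ih(\theta_i)\big)
	\le\sum_ia_i\theta_iL_i=1.
$$
Finally, $L_p(\mathcal{M})$ has type $p$ \cite[\S 5]{PX03}, that is,
$\E\|\sum_i\xi_i\|^p\lesssim\sum_i\E\|\xi_i\|^p$ for independent centered
$\xi_i$. Applying this conditionally on $Z$ gives
$$
	\E\|X-Z\|^p\lesssim\sum_iL_i\,\E|\delta_i-\theta_i\one_{A_i}|^p
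	\le 2\sum_ia_i\theta_iL_i=2.
$$
Thus $R_p(T)\lesssim 1$, as required.
\end{proof}

\end{document}
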